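\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}[lemma]{Proposition}

\begin{document}

\title[Exponential separation of Pisot and Salem numbers]{A proof of exponential separation for Pisot and Salem numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two distinct Pisot or Salem numbers of degree at most $n$ in a fixed bounded interval differ by at least $e^{-Cn}$. This removes the logarithm from Mahler's bound $e^{-Cn\log n}$, and the exponential order is best possible. It gives a positive answer, for Pisot and Salem roots, to Hochman's question on the separation of roots of polynomials with coefficients $0,\pm1$. The theorem extends to algebraic integers of bounded Mahler measure when all conjugates outside the unit circle are compared at once. We also prove exponential separation for non-conjugate non-reciprocal algebraic numbers of bounded Mahler measure, and give an application to short geodesics on arithmetic hyperbolic orbifolds.
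\end{abstract}

\maketitle

\section{Introduction and main results}

This paper determines the order of the logarithm of the smallest gap between Pisot or Salem numbers of large degree. By Mahler's discriminant inequality~\cite{mahler}, distinct algebraic numbers of degree at most $n$ and bounded Mahler measure are at distance at least $e^{-Cn\log n}$. The same bound holds for the roots of polynomials of degree at most $n$ with coefficients $0,\pm1$. In connection with Bernoulli convolutions, Hochman (\cite{hochman}, Question~1.10; see also Varj\'u~\cite{varju}, section~3) asked whether it can be replaced there by $e^{-Cn}$. We prove that it can for Pisot and Salem numbers. The proof combines the integral square root series of Dimitrov~\cite{dimitrov} with an estimate for the change in logarithmic capacity when short arcs are added to a compact set.

Call a root of a polynomial \emph{outer} if its modulus exceeds $1$. A real algebraic integer $\theta>1$ is a \emph{Pisot or Salem number} if it is the only outer root of its minimal polynomial. It is a Salem number if some conjugate lies on the unit circle, and a Pisot number otherwise.

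\begin{thm}\label{main}
Let $\theta>\theta'$ be Pisot or Salem numbers of degree at most $n$. Then
$$
\theta-\theta' \;\geq\; \log\frac{\theta}{\theta'} \;\geq\; \frac{10^{-8}}{n^{2}\,\theta^{60}}\,\exp\big(-100\,n\,(\log\theta)^2\big).
$$
\end{thm}

Thus a Pisot or Salem number of degree at most $n$ in a given bounded interval is determined by its first $O(n)$ digits. We show in~\ref{sharp} that this many are needed. For Hochman's question we obtain the following.

\begin{corol}\label{hoch}
Let $\theta\neq\theta'$ be Pisot or Salem numbers, each a root of a non-zero polynomial of degree at most $n$ with coefficients $0,\pm1$. Then $|\theta-\theta'|\geq e^{-80n}$.
\end{corol}

We do not settle Hochman's question for arbitrary roots. The method does allow any number of outer conjugates, provided that they are all compared simultaneously. As usual, the Mahler measure of $P=a\prod(X-\alpha_i)$ is $M(P)=|a|\prod\max(1,|\alpha_i|)$.

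\begin{thm}\label{general}
Let $P,Q\in\Z[X]$ be monic and irreducible, of degree at most $n$ and Mahler measure at most $M$. Assume that no root of $P$ is the product of a root of $Q$ and a root of unity. Assume also that $P$ and $Q$ have the same number $s\geq1$ of outer roots, and list these in any order as $\alpha_1,\ldots,\alpha_s$ and $\beta_1,\ldots,\beta_s$. Then
$$
\max_{1\leq i\leq s}|\alpha_i-\beta_i| \;\geq\; \frac{10^{-8}}{n^{2}M^{120}}\,\exp\big(-200\,n\,(\log M)^2\big).
$$
\end{thm}

Both theorems are deduced from Proposition~\ref{pairs}. For non-reciprocal numbers a different and elementary argument separates a single pair of roots; this is Theorem~\ref{nonrec}.

In outline, the proof of Theorem~\ref{main} runs as follows. Let $F$ be the product of the minimal polynomials of $\theta$ and $\theta'$, and consider
\begin{equation}\label{series}
Y_F(x):=\prod_{\alpha:\,F(\alpha)=0}\big(1-\alpha^2/x\big)^{1/2}\big(1-\alpha^4/x\big)^{1/2}.
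\end{equation}
Dimitrov proved that the expansion of such a product at infinity has integer coefficients. Here it is not a rational function, so by P\'olya's theorem every system of cuts making it single-valued has capacity at least $1$. The branch points in the unit disk can be joined to the origin by radial cuts of capacity at most $1-c/n$. The four remaining ones can be left disconnected from the disk: we join $\theta^2$ to $\theta'^2$, and $\theta^4$ to $\theta'^4$. If $\theta$ is bounded and $\theta-\theta'=e^{-L}$, these two cuts raise the capacity by only $O(1/L)$. Hence $L=O(n)$.

\section{The arithmetic input: root squaring modulo $4$ and an irrational series with integer coefficients}

For a monic polynomial $F=\prod_{i=1}^N(X-\alpha_i)\in\Z[X]$ we write
$$
F_k:=\prod_{i=1}^N(X-\alpha_i^k)\in\Z[X].
$$
The product~(\ref{series}) runs over the roots with multiplicity, and each square root takes the value $1$ at $x=\infty$. The next lemma is Proposition~2.2 of~\cite{dimitrov}. The congruence behind it goes back to Smyth~\cite{smyth} and, independently, Arnold. We give a short proof by Graeffe's root squaring.

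\begin{lemma}[Dimitrov]\label{integral}
For every monic $F\in\Z[X]$ we have $Y_F\in\Z[[1/x]]$.
\end{lemma}

\begin{proof}
For $R(T)=A(T^2)+TB(T^2)\in\Z[T]$, put $\mathcal{G}(R):=A^2-TB^2$. Then $\mathcal{G}(R)\equiv R \bmod 2$. Moreover, $R\equiv R'\bmod 2$ implies $\mathcal{G}(R)\equiv\mathcal{G}(R')\bmod 4$.

Let $R_k:=\prod_i(1-\alpha_i^kT)$. Since $\mathcal{G}(R)(T^2)=R(T)R(-T)$, we have $R_2=\mathcal{G}(R_1)$ and $R_4=\mathcal{G}(R_2)$. Therefore $R_2\equiv R_1\bmod 2$, and so $R_4\equiv R_2\bmod 4$. As $R_2(0)=R_4(0)=1$, we may write $R_4=R_2(1+4V)$ with $V\in T\Z[[T]]$. The binomial series of $\sqrt{1+4V}$ has integer coefficients, whence
$$
\sqrt{R_2R_4}=R_2\sqrt{1+4V}\in\Z[[T]].
$$
Now put $T=1/x$.
\end{proof}

\begin{lemma}\label{irrational}
If $F_2$ has an outer root of odd multiplicity, then $Y_F$ is not a rational function.
\end{lemma}

\begin{proof}
Let $z$ be such a root of least modulus. Its multiplicity in $F_4$ is the sum of the multiplicities in $F_2$ of its two square roots. These have modulus strictly between $1$ and $|z|$, so both multiplicities are even. Hence $Y_F^2=x^{-2N}F_2(x)F_4(x)$ vanishes to odd order at $z$.
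\end{proof}

\section{The analytic input: the capacity of a hedgehog together with short arcs}

We write $\capa K$ for the logarithmic capacity of a compact set $K\subset\C$, and $g_\Omega(z,w)$ for the Green function of a domain $\Omega$ in the Riemann sphere $\widehat{\C}$. If $\capa K>0$ and $\Omega$ is the component of $\widehat{\C}\setminus K$ containing $\infty$, then
\begin{equation}\label{robin}
g_\Omega(z,\infty)=\log|z|-\log\capa K+o(1),\qquad z\to\infty.
\end{equation}
Green functions are positive and symmetric. They also satisfy the subordination principle: $g_{\Omega}(\varphi(z),\varphi(w))\geq g_{\Omega'}(z,w)$ for every non-constant holomorphic map $\varphi:\Omega'\to\Omega$, and in particular for an inclusion. For all this see Ransford~\cite{ransford}, sections~4.4 and~5.2.

The \emph{hedgehog} with vertices $v_1,\ldots,v_q\in\C$ is the set $\{0\}\cup[0,v_1]\cup\cdots\cup[0,v_q]$. We use Dubinin's inequality~\cite{dubinin} in the form given in Theorem~3 of~\cite{dimitrov}.

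\begin{thm}[Dubinin]\label{dub}
A hedgehog with at most $q$ vertices, all in the disk $|z|\leq r$, has capacity at most $4^{-1/q}r$.
\end{thm}

The cost of adding further sets is controlled by the maximum principle.

\begin{lemma}\label{perturb}
Let $K_0\neq\{0\}$ be a hedgehog, and $\Omega:=\widehat{\C}\setminus K_0$. Let $\Gamma_j\subset\C\setminus K_0$ be finitely many compact sets, with marked points $a_j\in\Gamma_j$. Suppose that
$$
g_\Omega(z,\infty)\leq\gamma_j\quad\text{and}\quad g_\Omega(z,a_j)\geq\Lambda>0\qquad\text{for all } z\in\Gamma_j .
$$
Then $K:=K_0\cup\bigcup_j\Gamma_j$ satisfies
$$
\log\capa K\leq\log\capa K_0+\frac{1}{\Lambda}\sum_j\gamma_j^2 .
$$
\end{lemma}

\begin{proof}
Let $U$ be the component of $\widehat{\C}\setminus K$ containing $\infty$, and put
$$
u(z):=g_\Omega(z,\infty)-\sum_j\frac{\gamma_j}{\Lambda}\,g_\Omega(z,a_j)-g_U(z,\infty).
$$
This function is harmonic on $U$, including at $\infty$, where the logarithmic poles cancel. We claim that $\limsup_{z\to\zeta}u(z)\leq0$ at every $\zeta\in\partial U$. If $\zeta\in K_0$, then $u(z)\leq g_\Omega(z,\infty)$, which tends to $0$ because $\Omega$ is simply connected. If $\zeta\in\Gamma_j$, then
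$$
u(z)\leq g_\Omega(z,\infty)-\frac{\gamma_j}{\Lambda}\,g_\Omega(z,a_j),
$$
and by hypothesis the right-hand side tends to a limit in $[-\infty,0]$. This proves the claim, and it follows that $u(\infty)\leq0$. By~(\ref{robin}) and symmetry,
$$
u(\infty)=\log\capa K-\log\capa K_0-\sum_j\frac{\gamma_j}{\Lambda}\,g_\Omega(a_j,\infty).
$$
Since $g_\Omega(a_j,\infty)\leq\gamma_j$, the lemma follows.
\end{proof}

The vertices of our hedgehogs may be unevenly distributed in angle. To get a uniform bound for the Green function we add a regular star.

\begin{propo}\label{capacity}
Let $N\geq1$, and let $H$ be a hedgehog with at most $2N$ vertices, all in the disk $|z|\leq r$. Let $0<\delta<w$. Consider finitely many arcs
$$
\Gamma_j=\{a_je^{t\xi_j}:0\leq t\leq1\},\qquad |\xi_j|\leq\delta,\quad \mathrm{Re}\,\xi_j\leq0,
$$
such that $h_j:=\log(|a_j|/r)\geq w$. Then
$$
\log\capa\Big(H\cup\bigcup_j\Gamma_j\Big)\leq\log r-\frac{\log4}{3N}+\frac{1}{\log(w/\delta)}\sum_j\Big(h_j+\frac2N\Big)^2 .
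$$
\end{propo}

\begin{proof}
By scaling we may take $r=1$. Let $S:=\{z:z^N\in[0,1]\}$, which is the hedgehog with vertices at the $N$-th roots of unity. Put $K_0:=H\cup S$ and $\Omega:=\widehat{\C}\setminus K_0$. Theorem~\ref{dub} gives $\log\capa K_0\leq-(\log4)/(3N)$. On $\Gamma_j$ we have $0<w-\delta\leq\log|z|\leq h_j$, so $\Gamma_j$ is disjoint from $K_0$.

The Green function of $\widehat{\C}\setminus S$ with pole at $\infty$ is $N^{-1}\log|\omega|$, where $\omega+\omega^{-1}=4z^N-2$ and $|\omega|\geq1$. For $|z|\geq1$ we have $|\omega|\leq4|z|^N+3\leq e^2|z|^N$. As $\Omega\subset\widehat{\C}\setminus S$, we get
$$
g_\Omega(z,\infty)\leq\log|z|+\frac2N\leq h_j+\frac2N\qquad\text{for } z\in\Gamma_j .
$$

Next, the exponential function maps the right half-plane into $\Omega$. Write $a_j=e^{v_0}$, and write $z\in\Gamma_j$ as $e^{v}$ with $v=v_0+t\xi_j$. Then $\mathrm{Re}\,v>0$ and $\mathrm{Re}\,v_0=h_j\geq w$. By subordination,
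$$
g_\Omega(z,a_j)\geq\log\Big|\frac{v+\overline{v_0}}{v-v_0}\Big|\geq\log\frac{w}{\delta}.
$$
The proposition follows from Lemma~\ref{perturb} and the monotonicity of capacity.
\end{proof}

\section{Combining the two inputs: P\'olya's rationality theorem}

The two preceding sections are linked by the following classical theorem (P\'olya~\cite{polya}; see also Amice~\cite{amice}, \emph{Th\'eor\`eme 5.4.6}).

\begin{thm}[P\'olya]\label{pol}
Let $K\subset\C$ be compact with $\capa K<1$. Let $Y$ be holomorphic on the component of $\widehat{\C}\setminus K$ containing $\infty$. If the expansion of $Y$ at $\infty$ lies in $\Z[[1/x]]$, then $Y$ is rational.
\end{thm}

Our central estimate says that the outer roots of an integer polynomial cannot all come in very close pairs.

\begin{propo}\label{pairs}
Let $F\in\Z[X]$ be monic of degree $N\geq2$, and suppose that $F_2$ has an outer root of odd multiplicity. Suppose that the outer roots of $F$, with multiplicity, are arranged in pairs $(\alpha_i,\beta_i)$, $1\leq i\leq s$, where
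$$
|\beta_i|\leq|\alpha_i|,\qquad \beta_i=\alpha_ie^{\eta_i},\qquad|\eta_i|\leq\eta .
$$
Put $\ell_i:=\log|\alpha_i|$. Then
$$
\eta\geq\frac{10^{-7}}{N^{2}}\exp\Big(-50N\sum_{i=1}^s\ell_i^2-60\sum_{i=1}^s\ell_i\Big).
$$
\end{propo}

\begin{proof}
We have $\eta>0$, for otherwise all outer roots of $F$, and hence of $F_2$, would have even multiplicity. Put
$$
w:=\frac{1}{20N(N+1)}\geq\frac{1}{30N^2}.
$$
If $4\eta\geq w$ we are done. Assume therefore that $\Lambda:=\log\big(w/(4\eta)\big)>0$.

We first choose a radius. The numbers $k\ell_i$, for $k\in\{2,4\}$ and $1\leq i\leq s$, are at most $2s\leq N$ in number. Hence one of the $N+1$ intervals $(jw,(j+1)w]$, $0\leq j\leq N$, contains none of them. Fix such a $j$ and put $r:=e^{jw}$, so that $0\leq\log r<1/(20N)$. Call $(i,k)$ \emph{near} if $k\ell_i\leq\log r$, and \emph{far} otherwise. If $(i,k)$ is far, then $k\ell_i-\log r>w$.

We now define the cuts. Let $H$ be the hedgehog whose vertices are the points $\gamma^2,\gamma^4$ for the roots $\gamma$ of $F$ with $|\gamma|\leq1$, together with the points $\alpha_i^k,\beta_i^k$ for the near $(i,k)$. It has at most $2N$ vertices, all in $|z|\leq r$. For each far $(i,k)$ let
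$$
\Gamma_{i,k}:=\{\alpha_i^ke^{tk\eta_i}:0\leq t\leq1\},
$$
an arc running from $\alpha_i^k$ to $\beta_i^k$. Let $K$ be the union of $H$ and these arcs.

The series $Y_F$ extends holomorphically to $\widehat{\C}\setminus K$. Indeed, a vertex $v$ of $H$ contributes to~(\ref{series}) the factor $(1-v/x)^{1/2}$, whose principal branch is holomorphic off $[0,v]$. A far $(i,k)$ contributes
$$
\big(1-\alpha_i^k/x\big)^{1/2}\big(1-\beta_i^k/x\big)^{1/2}
=\big(1-\alpha_i^k/x\big)\exp\Big(\frac12\int_{\Gamma_{i,k}}\frac{dz}{z-x}\Big),
$$
which is holomorphic off $\Gamma_{i,k}\cup\{0\}$. These are all the factors of $Y_F$.

By Lemmas~\ref{integral} and~\ref{irrational}, the series $Y_F$ has integer coefficients and is not rational. Theorem~\ref{pol} therefore gives $\capa K\geq1$. Applying Proposition~\ref{capacity} with $\delta=4\eta$, we obtain
$$
0\leq\frac{1}{20N}-\frac{\log4}{3N}+\frac1\Lambda\sum_{i=1}^s\Big[\Big(2\ell_i+\frac2N\Big)^2+\Big(4\ell_i+\frac2N\Big)^2\Big].
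$$
Since $(\log4)/3-1/20>2/5$ and $s\leq N/2$, it follows that
$$
\Lambda\leq\frac{5N}{2}\sum_{i=1}^s\Big(20\ell_i^2+\frac{24\ell_i}{N}+\frac{8}{N^2}\Big)
\leq50N\sum_{i=1}^s\ell_i^2+60\sum_{i=1}^s\ell_i+10 .
$$
Finally, $\eta=\frac{w}{4}e^{-\Lambda}\geq e^{-\Lambda}/(120N^2)$, and $120\,e^{10}<10^7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F$ be the product of the minimal polynomials of $\theta$ and $\theta'$. It has degree $N\leq2n$, and its outer roots are the simple roots $\theta$ and $\theta'$. As $\theta^2\neq\theta'^2$, the number $\theta^2$ is a simple root of $F_2$. Proposition~\ref{pairs}, with $s=1$ and $\eta=\log(\theta/\theta')$, gives the second inequality. The first holds because $\theta'>1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hoch}]
Say $\theta>\theta'$. By Cauchy's bound $\theta<2$, and clearly $n\geq2$. Theorem~\ref{main} gives
$$
-\log(\theta-\theta')\leq100(\log2)^2n+2\log n+\log(10^8\cdot2^{60})\leq48.1n+n+61\leq80n.
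\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $\varepsilon:=\max_i|\alpha_i-\beta_i|$. We may assume $\varepsilon\leq1/2$. Then $|\beta_i/\alpha_i-1|\leq\varepsilon$, so $\beta_i=\alpha_ie^{\eta_i}$ with $|\eta_i|\leq2\varepsilon$.

Let $q$ be the largest power of $2$ such that $P=\widetilde P(X^q)$ and $Q=\widetilde Q(X^q)$ with $\widetilde P,\widetilde Q\in\Z[X]$. These two polynomials are irreducible, have degree at most $n/q$, and have the same Mahler measures as $P$ and $Q$. Form a bipartite multigraph on their outer roots, with one edge from $\alpha_i^q$ to $\beta_i^q$ for each $i$. It is $q$-regular, so by K\H{o}nig's theorem it has a perfect matching. Putting the root of larger modulus first in each matched pair, we arrange the outer roots of $F:=\widetilde P\widetilde Q$ as in Proposition~\ref{pairs}, with $\eta=2q\varepsilon$.

By the choice of $q$, one of the two factors, say $\widetilde P$, is not an even polynomial. Then no two of its roots are opposite. Indeed, irreducibility would otherwise force $\widetilde P(-X)=\pm\widetilde P(X)$, and the sign would be $+$ because $\widetilde P(0)\neq0$. By the hypothesis on roots of unity, no root of $\widetilde P$ is equal or opposite to a root of $\widetilde Q$. Hence the square of any outer root of $\widetilde P$ is a simple root of $F_2$.

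Proposition~\ref{pairs} now applies, with $N\leq2n/q$, $\sum\ell_i\leq2\log M$ and $\sum\ell_i^2\leq2(\log M)^2$. It gives
$$
2q\varepsilon\geq\frac{10^{-7}q^2}{4n^2M^{120}}\exp\big(-200\,n(\log M)^2\big),
$$
which implies the theorem.
\end{proof}

\section{Further results and questions}

We close by showing that Theorem~\ref{main} has the right order in $n$, comparing it with earlier bounds, treating non-reciprocal numbers, and giving a geometric application. For a polynomial $f$ of degree $d$ we write $f^{\star}(X):=X^df(1/X)$.

\subsection{}\label{sharp}
Let $\Delta_n(B)$ be the least distance between two distinct Pisot or Salem numbers of degree at most $n$ in $(1,B)$. A non-zero algebraic number is \emph{non-reciprocal} if it is not conjugate to its inverse. The following applies to every $B>1.3247\ldots$, on taking for $\theta$ the real root of $X^3-X-1$.

\begin{corol}\label{order}
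If $\theta<B$ is a non-reciprocal Pisot number, then
$$
\log\theta\leq\liminf_{n\to\infty}\frac{-\log\Delta_n(B)}{n}\leq\limsup_{n\to\infty}\frac{-\log\Delta_n(B)}{n}\leq100(\log B)^2 .
$$
The same holds if only Salem numbers are allowed in the definition of $\Delta_n(B)$.
\end{corol}

\begin{proof}
The upper bound is Theorem~\ref{main}. The lower bound comes from Salem's construction~\cite{salem}, which we recall. Let $f$ be the minimal polynomial of $\theta$. On the unit circle $|f^{\star}|=|f|\neq0$. By Rouch\'e's theorem, $X^kf+tf^{\star}$ has at most one outer root when $k\geq1$ and $|t|<1$. By continuity the same holds for $t=\pm1$.

The function $f/f^{\star}$ has a simple zero at $\theta$. By the intermediate value theorem, for large $k$ the polynomial $X^kf\pm f^{\star}$ has a real root
$$
\tau_k^{\pm}=\theta\mp\Big(\frac{f^{\star}(\theta)}{f'(\theta)}+o(1)\Big)\theta^{-k}.
$$
Its roots are permuted by inversion, so all of them except $\tau_k^\pm$ and $1/\tau_k^\pm$ lie on the unit circle. Thus $\tau_k^\pm$ is a Salem number unless $\tau_k^\pm+1/\tau_k^\pm\in\Z$, which happens for only finitely many $k$. The numbers $\tau_k^+$ and $\tau_k^-$ are distinct, have degree at most $k+\deg f$, and differ by $O(\theta^{-k})$.
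\end{proof}

Corollary~\ref{hoch} has the right order too. For large $n$, the polynomials
$$
X^n-X^{n-1}-\cdots-X-1\quad\text{and}\quad X^n-X^{n-1}-\cdots-X+1
$$
are the classical examples with a Pisot root $2-(1+o(1))2^{-n}$ and a Salem root $2-(3+o(1))2^{-n}$, respectively.

\subsection{}
Mahler~\cite{mahler} proved that any two roots of a squarefree $F\in\Z[X]$ of degree $N$ are at distance greater than
$$
\sqrt3\,N^{-(N+2)/2}M(F)^{1-N}.
$$
In the setting of Theorem~\ref{main} this gives $-\log(\theta-\theta')\leq n\log n+O_\theta(n)$. We know of no earlier bound of smaller order for Salem numbers of comparable degrees. Our constants are not optimized, and the gain over Mahler's bound is asymptotic in $n$.

When the degrees are far apart, the logarithm was removed by Mignotte~\cite{mignotte}. In the form recorded in~\cite{varju}, his result separates an algebraic number $\alpha$ of degree at most $m$ by $C^{-n}M(\alpha)^{-2n}$ from any other root of a polynomial with coefficients $0,\pm1$ and degree less than $n$, provided $n>m(\log m)^2$. For the different problem of fixed degree and growing height, see Evertse~\cite{evertse}. Other uses of Dimitrov's method, such as those of Pritsker~\cite{pritsker} and Habegger--Schmidt~\cite{hs}, concern lower bounds for the house and for canonical heights.

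The usual route to a separation bound is to estimate all the other factors in a resultant or a discriminant. To obtain Theorem~\ref{main} from a uniform estimate of this kind, one would have to solve Lehmer's problem for Salem numbers. Indeed, suppose that $|\Res(P,Q)|\leq C^n$ whenever $P$ and $Q$ are minimal polynomials of Salem numbers of degree $n$ in $(1,2)$. Fix a prime $p>C$, and let $P$ be the minimal polynomial of a Salem number $\tau$ of degree $n$. Then $P_p$ is the minimal polynomial of the Salem number $\tau^p$, and $\Res(P,P_p)$ is a non-zero multiple of $p^n$ (Dobrowolski~\cite{dobrowolski}). It would follow that $\tau\geq2^{1/p}$.

\subsection{}
For non-reciprocal numbers, on the other hand, the resultant can be estimated without any loss of a logarithm. We use the non-zero integer $\Res(P,P^{\star})$, as Breusch~\cite{breusch} and Cassels~\cite{cassels} did for other purposes. We combine it with the Cauchy--Schwarz inequality for logarithmic energy, a familiar tool in quantitative equidistribution~\cite{frl}. Below, $M(\alpha)$ is the Mahler measure of the primitive minimal polynomial of $\alpha$ over $\Z$.

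\begin{thm}\label{nonrec}
Let $\alpha$ and $\beta$ be non-reciprocal algebraic numbers of degrees $m\leq n$, not conjugate to each other. Then
$$
|\alpha-\beta|\geq|1-\alpha\bar\beta|\,\exp\Big(-\big(\sqrt{n\log M(\alpha)}+\sqrt{m\log M(\beta)}\,\big)^2\Big).
$$
If both Mahler measures are at most $M$, then also $|\alpha-\beta|\geq(2n)^{-2}M^{-6n}$.
\end{thm}

\begin{proof}
Let $P=a\prod(X-\alpha_i)$ and $Q=b\prod(X-\beta_j)$ be the primitive minimal polynomials, with $\alpha_1=\alpha$ and $\beta_1=\beta$. Neither has a root on the unit circle, since such a root would be conjugate to its inverse.

For $|z|<1$ put $z^\flat:=z$, and for $|z|>1$ put $z^\flat:=1/\bar z$. Let
$$
D(z,w):=\max(|z-w|,|1-z\bar w|).
$$
When $z$ and $w$ lie in the unit disk, the second term is the larger. Replacing $z$ by $1/\bar z$ interchanges the two terms and divides them by $|z|$. Hence
\begin{equation}\label{D}
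D(z,w)=\max(1,|z|)\max(1,|w|)\,\big|1-z^\flat\overline{w^\flat}\big| .
\end{equation}
Put $s_k(P):=\sum_i(\alpha_i^\flat)^k$, which is real, and define $s_k(Q)$ likewise. Expanding the logarithm gives
$$
E(P,Q):=-\sum_{i,j}\log\big|1-\alpha_i^\flat\overline{\beta_j^\flat}\big|=\sum_{k\geq1}\frac{s_k(P)s_k(Q)}{k}.
$$

The polynomials $P$ and $P^{\star}$ are coprime. By~(\ref{D}),
$$
1\leq|\Res(P,P^{\star})|=|a|^{2m}\prod_{i,j}|1-\alpha_i\bar\alpha_j|\leq M(\alpha)^{2m}e^{-E(P,P)}.
$$
So $E(P,P)\leq2m\log M(\alpha)$, and similarly $E(Q,Q)\leq2n\log M(\beta)$. By Cauchy--Schwarz,
$$
-E(P,Q)\leq2\sqrt{mn\log M(\alpha)\log M(\beta)} .
$$
In the non-zero integer $\Res(P,Q)$, bound every factor $|\alpha_i-\beta_j|$ other than $|\alpha-\beta|$ by $D(\alpha_i,\beta_j)$. This gives
$$
1\leq\frac{|\alpha-\beta|}{D(\alpha,\beta)}\,M(\alpha)^nM(\beta)^me^{-E(P,Q)},
$$
and therefore
\begin{equation}\label{withD}
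|\alpha-\beta|\geq D(\alpha,\beta)\exp\Big(-\big(\sqrt{n\log M(\alpha)}+\sqrt{m\log M(\beta)}\,\big)^2\Big).
\end{equation}
The first assertion follows.

For the second we bound $D(\alpha,\beta)$ from below. Put $\rho:=1-m^{-2}$ and $z_{ij}:=\alpha_i^\flat\overline{\alpha_j^\flat}$. Then
$$
\sum_{i,j}\log\Big|\frac{1-\rho z_{ij}}{1-z_{ij}}\Big|=\sum_{k\geq1}(1-\rho^k)\frac{s_k(P)^2}{k}\leq E(P,P)\leq2m\log M .
$$
For $|z|<1$, the real part of $(1-\rho z)/(1-z)=\rho+(1-\rho)/(1-z)$ is at least $(1+\rho)/2$. So the quotients with $(i,j)\neq(1,1)$ have a product of modulus at least $(1-\frac{1}{2m^2})^{m^2-1}\geq\frac12$. The remaining quotient is at least $m^{-2}/(1-|\alpha^\flat|^2)$. Hence $1-|\alpha^\flat|^2\geq\frac12m^{-2}M^{-2m}$. By~(\ref{D}),
$$
D(\alpha,\beta)\geq1-|\alpha^\flat|\geq(2m)^{-2}M^{-2m}\geq(2n)^{-2}M^{-2n}.
$$
The exponential in~(\ref{withD}) is at least $M^{-4n}$, and the proof is complete.
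\end{proof}

Bounded Mahler measure is a natural hypothesis in the setting of Hochman's question. By Breuillard and Varj\'u~\cite{bv} (see also~\cite{varju}, section~3), the algebraic parameters whose Bernoulli convolution has Garsia entropy at most $h<\log2$ have Mahler measure bounded in terms of $h$. So any two such parameters that are non-reciprocal, non-conjugate and of degree at most $n$ differ by at least $e^{-C(h)n}$.

\subsection{}
The degree of the field of definition of an arithmetic lattice is at most logarithmic in its covolume. Bounds that are exponential in the degree thus become polynomial in the volume. In the next statement all orbifolds are orientable, and no commensurability is assumed. Mahler's inequality would give $V^{-C\log\log V}$ in place of $V^{-C}$.

\begin{corol}
For every $L>0$ there is a constant $C$ such that the following hold for all $V\geq2$.
\begin{itemize}
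\item[(i)] Let $\ell'<\ell\leq L$ be lengths of closed geodesics on two arithmetic hyperbolic $2$-orbifolds of area at most $V$. Then $\ell-\ell'\geq V^{-C}$.
\item[(ii)] Let $\ell+i\phi$, with $0<\ell\leq L$, be the complex length of a closed geodesic on an arithmetic hyperbolic $3$-orbifold of volume at most $V$. Then the distance from $\phi$ to $\pi\Z$ is either zero or at least $V^{-C}$.
\end{itemize}
\end{corol}

\begin{proof}
Let $k$ be the invariant trace field of an arithmetic lattice of covolume at most $V$ in $\mathrm{PSL}_2(\R)$ or $\mathrm{PSL}_2(\C)$, and let $d$ be its degree. Then $d\leq c_1\log V+c_2$ with absolute constants (\cite{bgls}, section~3).

Let $\gamma$ be an element of the lattice with complex length $\ell+i\phi$, where $\phi=0$ in case~(i). Put $u:=e^{\ell+i\phi}$. Then $t:=\mathrm{tr}\,\gamma^2=u+u^{-1}$ is an integer of $k$, and $\sigma(t)\in[-2,2]$ for every embedding $\sigma:k\hookrightarrow\C$ other than the identity and complex conjugation (\cite{mr}, chapters~8 and~12). Consider
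$$
F:=\prod_{\sigma:k\hookrightarrow\C}\big(X^2-\sigma(t)X+1\big)\in\Z[X].
$$
In case~(i) its only outer root is $e^\ell$. So $e^\ell$ is a Pisot or Salem number of degree at most $2d$. The same argument applies to $e^{\ell'}$, and Theorem~\ref{main} gives the claim.

In case~(ii) the outer roots of $F$ are $u$ and $\bar u$. Let $\psi$ be the distance from $\phi$ to $\pi\Z$; we may assume $0<\psi<\pi/2$. Then $\bar u=ue^{\pm2i\psi}\neq\pm u$, so $u^2$ is a simple root of $F_2$. Proposition~\ref{pairs} gives
$$
2\psi\geq10^{-7}(2d)^{-2}\exp(-100\,d\ell^2-60\,\ell),
$$
and the claim follows from the bound on $d$.
\end{proof}

\subsection{Questions}
The main case left undecided is that of a single close pair of roots when other outer conjugates are present. \emph{For fixed $M$, are any two distinct algebraic numbers of degree at most $n$ and Mahler measure at most $M$ at distance at least $e^{-C(M)n}$?} Theorem~\ref{nonrec} does not apply when one of them is reciprocal, or when they are conjugate. In Proposition~\ref{pairs}, an unpaired root at a fixed distance outside the circle would require a cut of fixed length, which costs more than the gain of order $1/N$.

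A second question concerns uniformity in $\theta$. For non-reciprocal Pisot numbers $\theta>\theta'$ of degree at most $n$, Theorem~\ref{nonrec} gives $\theta-\theta'\geq(\theta\theta'-1)\theta^{-4n}$. \emph{Does a bound $\theta-\theta'\geq\theta^{-Cn}$, with $C$ absolute, hold for all Salem numbers $\theta>\theta'\geq2$ of degree at most $n$?} Theorem~\ref{main} gives a bound of this form on each bounded interval, and Mahler's inequality gives one for $\theta\geq n$. Finally, we do not know whether the sequence in Corollary~\ref{order} converges.

\end{document}
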